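\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{On the critical zeros of the Epstein zeta function of an arbitrary binary quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Epstein zeta function of every real positive definite binary quadratic form has a positive proportion of its zeros on the critical line, and that this proportion exceeds an absolute constant. No arithmetical or Diophantine condition is imposed on the form. The main new tool is a short mollifier for a sum of arbitrarily many squared Euler products.
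\end{abstract}

\noindent\emph{Keywords:} Epstein zeta function; Hardy's Theorem; Selberg's Theorem; mollifiers.\\
\emph{2020 Mathematics Subject Classification:} 11E45, 11M41, 11M26.

\tableofcontents

\section{Introduction}

To a positive definite form $Q(x,y)=ax^2+bxy+cy^2$ with real coefficients one attaches the Epstein zeta function
\begin{equation}
Z_2(s,Q)=\sum_{v\in\mathbb Z^2\setminus\{0\}}Q(v)^{-s},\qquad \re(s)>1 .
\end{equation}
It satisfies Hecke's functional equation and has $\sim\pi^{-1}T\log T$ zeros with ordinates in $[T,2T]$. In general it has no Euler product, and the Riemann hypothesis may fail for it \cite{DH}. Let $N_0(T,Q)$ count those of these zeros which have odd order and lie on $\re(s)=\frac12$.

Potter and Titchmarsh \cite{PT} proved in 1935 that $Z_2(s,Q)$ has infinitely many critical zeros, and Kober \cite{Ko} gave another proof. Later work bounded the gaps between them; see \cite{BSS}. Ribeiro and Yakubovich \cite{RY}, whose paper is our starting point, used the Selberg--Chowla formula to obtain Hardy's Theorem for a wide class of Dirichlet series. All these methods detect far fewer zeros than the order $T\log T$ which Selberg \cite{Se} reached for $\zeta(s)$.

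More is known when $Q$ is integral, for then $Z_2(s,Q)$ is a finite combination of Euler products. Bombieri and Hejhal \cite{BoH} showed, under the generalized Riemann hypothesis and a spacing hypothesis, that almost all zeros of such combinations are critical. Selberg found an unconditional method in degree one, and Lamzouri \cite{La} recently obtained $31\%$ for a combination of two Dirichlet $L$-functions. The result closest to ours is that of Rezvyakova \cite{Re}, who proved $N_0(T,Q)\gg_Q T\log T$ for integral forms of fundamental discriminant. Her proportion tends to zero as the class number grows. These arguments isolate one dominant Euler product, and they do not apply to irrational forms. For such forms Bajpai and Holm \cite{BaH} recently derived the mean square bound $O(T\log T)$ from \cite{EMM}, under a Diophantine condition.

We settle the order of magnitude for all forms. Our main result, Theorem \ref{main}, gives an absolute constant $c>0$ such that
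\begin{equation}\label{goal}
N_0(T,Q)\ge c\,T\log T\qquad\text{for every $Q$ and every }T\ge T_0(Q).
\end{equation}
The proof separates the heights $T$ into two kinds, both of which may occur infinitely often for the same form.
\begin{enumerate}
\item \textbf{Far heights}: $Q$ is not very close to a multiple of an integral form of small discriminant. In section 2 we show that the first and second moments of $Z_2$ are then of comparable strength, so that no mollifier is needed.
\item \textbf{Near heights}: $Q$ is very close to such a form. Then $Z_2$ behaves like a combination of Hecke $L$-functions whose number may be a power of $T$, and none of them need dominate. In section 3 we build one mollifier for the whole family, and in section 4 we apply it.
\end{enumerate}
Section 5 completes the proof and section 6 gives examples.

Several ideas are borrowed. Sign changes are detected as in \cite{HL,Se}. The determinant argument of Lemma \ref{pairs} is of the type used for rational points near a curve \cite{Hu}, and the use of large prime factors goes back to Chebyshev and Cassels \cite{Ca}. Theorem \ref{moll} uses the complex contractivity of noise operators, in the spirit of \cite{MN,EI}. Other debts are recorded where they arise.

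\subsection{Notation and Definitions}

We normalize $4ac-b^2=4$ and regard $\mathbb Z^2$ as a plane lattice of covolume one, with $|v|^2=\langle v,v\rangle=Q(v)$. The function $\pi^{-s}\Gamma(s)Z_2(s,Q)$ is invariant under $s\mapsto1-s$. Hence the Hardy function
\[
Z(t)=e^{i\vartheta(t)}Z_2(\tfrac12+it,Q),\qquad \vartheta(t)=\arg\big(\pi^{-it}\Gamma(\tfrac12+it)\big),
\]
is real, and $\vartheta'(t)=\log(t/\pi)+O(t^{-2})$. A small absolute constant $\varepsilon$ will be fixed in section 4.

\begin{definition}
We call $T$ a \emph{near height} for $Q$ if there is a primitive integral positive definite form $Q_0$, of discriminant $-D$ with $D\le T^\varepsilon$, such that the coefficients of $Q-\lambda Q_0$ are at most $T^{\varepsilon-1}$ in modulus, where $\lambda=2/\sqrt D$. Otherwise $T$ is a \emph{far height}.
\end{definition}

The following conventions apply throughout.
\begin{itemize}
\item $T$ is large in terms of $Q$ and all fixed parameters, $L=\log T$ and $L_2=\log L$. The letters $c,C$ denote positive absolute constants which may vary. Implied constants depend on $Q$ only where the dependence is absorbed by taking $T$ large.
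\item For an interval $I$ we put $\|F\|_I^2=|I|^{-1}\int_I|F|^2$. A statement holds \emph{outside a proportion} $\eta$ if it fails on a subset of $I$ of measure at most $\eta|I|$.
\item $k$ is a fixed smooth function with $1_{[-1,1]}\le k\le1_{[-2,2]}$, and $\hat\phi(y)=\int\phi(u)e^{iuy}du$.
\item $x=(x_p)$ is a sequence of independent uniform points of the unit circle, indexed by the primes. We write $\E$ and $\|\cdot\|_q$ for expectation and norms, $\partial_p$ for the derivative in $\arg x_p$, and $xp^{iv}$ for the sequence $(x_pp^{iv})_p$.
\item For a positive rational $r=m/n$ in lowest terms, $x^r=\prod x_p^{\operatorname{ord}_pr}$ and $\operatorname{ht}(r)=mn$. A \emph{polynomial of height $\le Y$} is a sum $P(x)=\sum_{\operatorname{ht}(r)\le Y}P_rx^r$. We put $P(t)=\sum P_rr^{-it}$.
\end{itemize}

\subsection{Preliminary results}

We use the classical inequality, valid for real $\mu_m$,
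\begin{equation}\label{gall}
\Big\|\sum_m c_me^{-it\mu_m}\Big\|_I^2\ll\sum_{|\mu_m-\mu_n|\le1/|I|}|c_mc_n| .
\end{equation}
If $P$ has height $\le T^{1/10}$ and $|I|\ge T^{1/2}$, termwise integration gives
\begin{equation}\label{transfer}
|I|^{-1}\int_IP(t)\,dt=\E P+O(T^{-1/5}\E|P|).
\end{equation}
Fix a smooth real $\omega$ with $\omega(\xi)+\omega(-\xi)=1$ and $\omega(\xi)=0$ for $\xi\ge1$.

\begin{lemma}\label{afe}
For $t\asymp T$ and $1\le R\le L$, uniformly over forms with minimum at least $T^{-1/100}$,
\[
Z(t)=2\re\Big(e^{i\vartheta(t)}\sum_vQ(v)^{-\frac12-it}\,\omega\Big(\frac1R\log\frac{\pi Q(v)}t\Big)\Big)+O(T^{-1/3}).
\]
\end{lemma}
\begin{proof}
The function $G(w)=-\int\omega'(\xi)e^{Rw\xi}d\xi$ is even and $G(0)=1$. Integrate the completed zeta function at $\frac12+it+w$ against $e^{-i\pi w/2}G(w)/w$ over $\re w=\pm1/L$. By the functional equation the two contributions are conjugate. By Stirling's formula the quotient of gamma factors, multiplied by $e^{-i\pi w/2}$, is $(t/\pi)^w(1+O((1+|w|^2)/t))$ wherever $G$ is not negligible. The convexity bound controls the error, and the main term gives the series when the contour is moved to the right.
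\end{proof}

\begin{lemma}\label{sign}
Let $|I|\ge T^{1/2}$ and $1\le B\le A/10$. Let $G$ be real and continuous, with at most $\eta|I|L/A$ sign changes in $I$. If $|\int k(u/A)G(t+u/L)\,du|\le\Delta A^{1/2}$ outside a proportion $O(\eta)$, then
\[
\int_{-B}^B|G(t+u/L)|\,du\le\eta^{-1}\Delta BA^{-1/2}\qquad\text{outside a proportion }O(\eta).
\]
\end{lemma}
\begin{proof}
Cut $I$ into blocks of length $A/(10L)$. All but a proportion $O(\eta)$ of them contain a point $t_1$ at which the hypothesis holds and which is farther than $2A/L$ from every sign change. Then $\int_{-A}^A|G(t_1+u/L)|\,du\le\Delta A^{1/2}$. So the integral in the conclusion has mean $O(\Delta BA^{-1/2})$ over the block, and Markov's inequality applies.
\end{proof}

\begin{lemma}\label{flat}
Let $A$ be large, $|I|\ge T^{1/2}$ and $H(t)=\sum_{n\le T^{2/A^2}}b_nn^{-it}$ with $\sum|b_n|\le T$. Outside a proportion $O(A^{-1/2})$, either $|H(t+u/L)|\le1/T$ for all real $|u|\le2A$, or
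\[
H(t+z/L)=H(t)\big(1+O(A^{-1/2})\big)\qquad\text{for all complex }|z|\le4A .
\]
\end{lemma}
\begin{proof}
Cut $I$ into intervals of length $L$. It suffices to treat one containing a point $t_1$ with $|H(t_1)|>1/T$. For $|z-t_1|\le20L$ we have $\log|H(z)/H(t_1)|\le CL^2/A^2$. Jensen's formula and Landau's lemma \cite[\S3.9]{Ti} give
\[
H'(z)/H(z)=\sum_\rho(z-\rho)^{-1}+O(L/A^2)\qquad(|z-t_1|\le2L),
\]
with $O(L^2/A^2)$ zeros $\rho$. By the classical weak type inequalities of Boole, Kolmogorov and Cartan, the real $t$ with $|\sum(t-\rho)^{-1}|>y$ or $\sum|t-\rho|^{-2}>y^2$ have measure $O(L^2/(A^2y))$. Take $y=LA^{-3/2}$ and expand $\log H$ about any other $t$.
\end{proof}

\section{The Epstein zeta function at a far height}

In this section $T$ is a far height, $I=[T,2T]$, and constants may depend on $\varepsilon$.

There is at most one unordered pair $\{\pm u,\pm u'\}$ of primitive vectors with
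\begin{equation}\label{unique}
|u||u'|\le T^{\varepsilon/10},\qquad|\langle u,u'\rangle|\le T^{\varepsilon/2-1}.
\end{equation}
Indeed, two pairs would give two independent integral linear forms nearly vanishing at $(a,b,c)$, and their cross product would make $T$ a near height. If such a pair exists, let $\sigma$ be the linear map with $\sigma u=u$ and $\sigma u'=-u'$; otherwise let $\sigma=1$. Since $Q(v)-Q(v')=\langle v-v',v+v'\rangle$,
\begin{equation}\label{four}
Q(v)\le T^{\varepsilon/20},\quad|Q(v')-Q(v)|\le T^{\varepsilon/2-1}\quad\Longrightarrow\quad v'\in\{\pm v,\pm\sigma v\}.
\end{equation}

\begin{lemma}\label{pairs}
If $c_v\ll1$, then $\big\|\sum_{Q(v)\le10T}c_vQ(v)^{-\frac12-it}\big\|_I^2\ll\sum|c_v|^2/Q(v)+o(L)$.
\end{lemma}
\begin{proof}
By \eqref{gall} it suffices to show that $\sum1/Q(v)=o(L)$, the sum being over pairs with $|Q(v)-Q(v')|\ll Q(v)/T$ and $v'\ne\pm v,\pm\sigma v$. Write $v-v'=gu$ and $v+v'=g'u'$ with $u,u'$ primitive. Split into $O(L^4)$ dyadic ranges, in which $Q(v)\asymp N$, the shorter of $v\pm v'$ has length $\asymp\sqrt N/R$, and (by symmetry) $|u|\asymp U$, $|u'|\asymp U'$ with $U\le U'$. The angle between $u$ and $u'$ is then $\frac\pi2+O(R/T)$.

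If a range contains $\mathcal N$ pairs $(u,u')$, it contributes $O(\mathcal N/(RUU'))$. Distinct directions of $u'$ are $\gg U'^{-2}$ apart, so $\mathcal N\ll U^2(1+RU'^2/T)$, and the contribution is
\[
\ll U/(RU')+UU'/T .
\]
The second terms have sum $O(1)$. The first terms have sum $o(1)$ over the ranges with $RU'/U>L^5$, and sum $O(L_2^2)$ over those with $U^2>TL^{-200}$. Of the other ranges, those with $U^2\le L^{200}$ are empty by \eqref{unique}. For the rest it is enough to prove $\mathcal N\le\rho U^2$, where $\rho=L^{-5}$.

Suppose the contrary, and rotate each $u'$ through a right angle. In suitable orthonormal coordinates, $\gg\rho U^2$ pairs have the form $u=u_1(1,X/U^2)$, $u'=u_1'(1,X'/U^2)$ with $|X|\le U^2$. Up to signs, $X$ determines the pair. The points $X$ are $\gg1$ apart, and $X'-X\ll\beta:=L^5U^2/T\le L^{-195}$. The determinant of four tensors $u\otimes u'$ is an integer. Hence, for any four pairs,
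\begin{equation}\label{det}
\det(1,\ X_i,\ X_iX_i',\ X_i'-X_i)_{i\le4}\quad\text{is $0$ or has modulus }\gg(U/U')^4\ge L^{-20}.
\end{equation}
This determinant is unchanged by a common translation of $X$ and $X'$. By the covering lemma for intervals, we may translate so that $0$ is one of the points and $[-\Delta,\Delta]$ contains $\gg\rho\Delta$ points for every $\Delta\le4U^2$.

Choose three points in $[-\Delta_0,\Delta_0]$, where $\Delta_0=C/\rho$. Let $p=p_0+p_1X+p_2XX'$ agree with $X'-X$ at them. The corresponding minor is nearly a Vandermonde determinant, and its modulus lies between $c$ and $C\rho^{-3}$.

Suppose that $p$ agrees with $X'-X$ at three points of $[-\Delta,\Delta]$ which are $\gg\rho\Delta$ apart, as it does for $\Delta=\Delta_0$. Interpolation gives
\begin{equation}\label{interp}
|p_0|+|p_1|\Delta+|p_2|\Delta^2\ll\beta\rho^{-3}.
\end{equation}
The determinant \eqref{det} of the three original points and any point of $[-2\Delta,2\Delta]$ is then $O(\beta\rho^{-6})$, so it vanishes. Thus $p=X'-X$ at all points of $[-2\Delta,2\Delta]$, and the supposition holds for $2\Delta$. By induction \eqref{interp} holds with $\Delta\asymp U^2$.

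Finally, the determinant of the three original tensors and a variable tensor is an integral bilinear form. By \eqref{interp} it equals $c_*\big(\langle u,u'\rangle+O(L^{20}|u||u'|/T)\big)$ in terms of the unrotated vectors, where $1\ll|c_*|\ll L^{30}$. This makes $T$ a near height, a contradiction.
\end{proof}

To bound the first moment from below we need to study the relation
\begin{equation}\label{rel}
|Q(v_1)Q(v_2)-Q(v_3)Q(v_4)|\le T^{\varepsilon/4-1}.
\end{equation}
Let $\gamma>0$ be sufficiently small in terms of $\varepsilon$. The exponents $c,C$ in the next two lemmas do not depend on $\gamma$.

\begin{lemma}\label{alg}
There exist $M\in[T^{\gamma^7},T^\gamma]$ and a primitive irreducible integral binary form $G$, of degree $2\le d\le C$ and with coefficients $\le M^{C\gamma}$, such that \eqref{rel} with all $Q(v_i)\le M^{1/3}$ implies
\[
|G(v_1)G(v_2)|=|G(v_3)G(v_4)| .
\]
If $d=2$, it also implies $\psi(v_1)+\psi(v_2)=\psi(v_3)+\psi(v_4)$. Here $\psi=G_1/G$, for an integral quadratic form $G_1$ which is not proportional to $G$ and has coefficients $\le M^{C\gamma}$.
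\end{lemma}
\begin{proof}
Let $\mathcal I(M)$ be the span of the quadratic forms $R$ in $(a,b,c)$ which have integer coefficients of modulus $\le M$ and satisfy $|R(Q)|\le T^{\varepsilon/4-1}$. Its dimension is at most $6$. So for some $M=T^{\gamma^i}$, $1\le i\le7$, it is spanned by such forms $R_1,\dots,R_6$ with coefficients $\le H=M^\gamma$. Each relation under consideration gives an element of $\mathcal I(M)$.

Call a number \emph{small} if it is algebraic of bounded degree and of height $H^{O(1)}$. Apply the Tarski--Seidenberg theorem with the parameters treated as variables. It shows that a subset of $\mathbb R$ defined by a fixed first order formula, with integer parameters of size $H^{O(1)}$, has small boundary points. A non-zero small number has modulus at least $H^{-C}$.

Work in the plane of forms with first coefficient $1$, and fix a compact rational box $\mathcal K$ of definite forms containing $Q/a$. Put $S=\sum R_i^2$. The minimum of $S$ on $\mathcal K$ is small and is $O(1/T)$, so it is zero. Let $\mathcal Z$ be the zero set of $S$ in $\mathcal K$. If $\mathcal Z$ is finite, its points are small. If it is infinite, one of its projections contains an interval of length $H^{-C}$, hence a small quadratic irrational, and the least point of $\mathcal Z$ above that number is small. This leaves two cases.

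\emph{$\mathcal Z$ has a small irrational point $Q'$.} Then $Q'(x,y)=|x-\alpha y|^2$ with $\alpha$ small and of degree $d\ge3$. Let $G$ be the homogenized minimal polynomial of $\alpha$, and take norms in $Q'(v_1)Q'(v_2)=Q'(v_3)Q'(v_4)$.

\emph{$\mathcal Z$ is a finite set of rational points.} Suppose the gradients of the $R_i$ span the plane at every point of $\mathcal Z$. Then the infimum of $S/\operatorname{dist}(\cdot,\mathcal Z)^2$ on $\mathcal K$ is positive and small. So $Q/a$ is within $H^CT^{\varepsilon/4-1}$ of $\mathcal Z$, and $T$ is a near height. Hence at some point $G$ of $\mathcal Z$ all the gradients annihilate a small rational direction $G_1\ne0$. Scale both to be primitive and integral. The multiplicative relation holds for $G+yG_1$ modulo $y^2$, and this gives both assertions.
\end{proof}

\begin{lemma}\label{cheb}
Put $\theta=\frac34$ if $d=2$ and $\theta=1$ if $d\ge3$. There is $N\in[M^c,M^{1/3}]$ with the following property. Let $\mathcal S$ be the set of primitive $v$ with $N^{0.9}\le Q(v)\le N$ such that $G(v)$ has a prime factor greater than $Q(v)^\theta$. Then $\sum_{v\in\mathcal S}1/Q(v)\gg\log N$.
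\end{lemma}
\begin{proof}
Let $F$ be the field generated by a root of $G$, and put $\mathcal A(u)=\sum_{\mathrm N\mathfrak p\le e^u}\log \mathrm N\mathfrak p/\mathrm N\mathfrak p$. The Hadamard product gives $-\zeta_F'/\zeta_F(1+y)\le1/y+\frac12\log|\operatorname{disc}F|+O(d)$. For $y=C/\log M$ and small $\gamma$, this implies $y^2\int_0^\infty\mathcal A(u)e^{-yu}du\le1.01$. Hence $\mathcal A(u)\le1.05u$ for some $u\in[c\log M,\frac15\log M]$. Put $N=e^{u/\theta}$, and let $N^{0.95}\le B^2\le N$.

There are at least $0.99\pi B^2$ vectors $v=gv_0$ with $|v|\le B$, $1\le g\le100$ and $v_0$ primitive. Removing narrow sectors about the roots of $G$ shows that
\[
\sum_v\log|G(v_0)|\ge0.98\,d\,\pi B^2\log B .
\]
We bound the part of this sum due to primes $p\le B^{2\theta}$.

A lattice of index $q$ contains $O(B^2/q+1)$ of the $v_0$. The primitive vectors within $p$-adic distance $p^{-i}$ of a given root of $G$ lie in a lattice of index $p^i$. Hence the higher prime powers and the primes dividing $\operatorname{disc}G$ contribute $O(B^2\log|2\operatorname{disc}G|)$. The primes in $(B^{2-\eta},B^2]$ contribute $O(\eta B^2\log B)$.

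For each remaining $p$, the solutions of $p\mid G(v)$ form one lattice of index $p$ for each prime ideal of norm $p$. If $w$ is a shortest vector of such a lattice, it has $\pi B^2/p+O(B/|w|)$ points in our disc. Since $|w|\ll\sqrt p$ and $p\mid G(w)$, the errors contribute $O(B^{2-\eta/2}L)$ in all. The main terms contribute at most $\pi B^2\mathcal A(u)\le2.22\,\theta\,\pi B^2\log B$.

Now $2.22\theta<0.98d$. So, for small $\eta$ and $\gamma$, there are $\gg B^2$ primitive vectors in the disc for which $G$ has a prime factor above $B^{2\theta}$. Sum over a geometric progression of $B$.
\end{proof}

\begin{theorem}\label{far}
At every large far height $T$ we have $N_0(T,Q)\gg T\log T$.
\end{theorem}
\begin{proof}
Put $P(t)=\sum_{v\in\mathcal S}Q(v)^{-\frac12-it}$. By \eqref{gall}, $\|P^2\|_I^2\ll\sum1/(Q(v_1)Q(v_2))$, summed over the solutions of \eqref{rel} in $\mathcal S$ for which $v_1$ is longest. By \eqref{four}, the first three vectors leave at most four choices for $v_4$. Let $p>Q(v_1)^\theta$ divide $G(v_1)$. We may assume that $p\mid G(v_3)$. A lattice of index greater than $Q(v_1)$ contains at most two primitive vectors of length $\le|v_1|$. So, if $d\ge3$, there are $O(1)$ choices of $v_3$ for each $v_1$.

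If $d=2$, then $p^2>|G(v_i)|$ for all $i$, and $p$ divides neither $\operatorname{disc}G$ nor the resultant of $G$ and $G_1$. If $p$ divides all four values, then $v_2$ and $v_3$ have $O(N^{1/3})$ choices each. This contribution is negligible, because $Q(v_2)\ge N^{0.9}$. Otherwise $\psi(v_1)-\psi(v_3)$ is $p$-integral, so
\[
G_1(v_1)G(v_3)-G_1(v_3)G(v_1)\equiv0\pmod{p^2}.
\]
By Hensel's lemma $v_3$ lies in one of two lattices of index $p^2$, and again has $O(1)$ choices. In all cases $\|P^2\|_I^2\ll L^2$.

Next take a smooth $w\ge0$ supported in $[1,2]$, with $\int w=1$. Insert the standard approximation $Z_2(\frac12+it,Q)=\sum Q(v')^{-\frac12-it}e^{-Q(v')/T^{10}}+O(1/T)$ into $\int w(t/T)Z_2\overline P\,dt$. For each $v\in\mathcal S$, only the $v'$ in \eqref{four} matter. Since $\inf_\xi\int w(y)(1+\cos\xi y)\,dy>0$, the real part of the integral is $\gg T\sum_{\mathcal S}1/Q(v)\gg TL$.

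For the upper bounds use Lemma \ref{afe} with $R=1$. Integration against $k(u/A)$ replaces $\omega(\xi)$ there by $A\,\omega(\xi)\hat k(-A\xi/L)$, with a negligible error. The dependence of either weight on $t$ is removed by writing it as its value at $T$ plus the integral of its derivative. For fixed $A$, Lemma \ref{pairs} then gives
\[
\|Z\|_I^2\ll L,\qquad\Big\|\int k(u/A)Z(t+u/L)\,du\Big\|_I^2\ll AL .
\]
By H\"older's inequality the mean of $|Z|$ is $\gg\sqrt L$. Hence $\int_{-1}^1|Z(t+u/L)|\,du\gg\sqrt L$ on a proportion $\gg1$ of $I$. If there were at most $\eta TL/A$ sign changes, with $\eta$ small and then $A$ large, this would contradict Lemma \ref{sign} with $\Delta=\sqrt L/\eta$.
\end{proof}

\section{A mollifier for a class of sums of Euler products}

\begin{definition}
A function $V$ belongs to the class $\mathcal E(X)$ if it is a finite sum
\[
V(x)=\sum_jw_j\exp\Big(\sum_{p\le X}\phi_{j,p}(x_p)\Big),\qquad w_j>0,
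\]
where the $\phi_{j,p}$ are smooth and real, and $|\phi_{j,p}|+|\partial_p\phi_{j,p}|\le100p^{-1/2}$.
\end{definition}

No estimate in this section depends on the weights or on the number of terms. For angles $\alpha=(\alpha_p)$ put $d(\alpha)=\sum_{p\le X}|\alpha_p|/p$. The first lemma uses an integration by parts familiar from the theory of spin glasses.

\begin{lemma}\label{stab}
For $V\in\mathcal E(X)$ and real $q$ we have $\big|\log\E\big(V(xe^{i\alpha})/V(x)\big)^q\big|\le C_q\,d(\alpha)$.
\end{lemma}
\begin{proof}
Let $R=V(xe^{is\alpha})/V(x)$, and let $\pi_j$ be the fraction of $V(xe^{is\alpha})$ due to its $j$-th term. Evaluating $\phi_{j,p}$ at $x_pe^{is\alpha_p}$, we have
\[
\frac d{ds}\E R^q=q\sum_{p,j}\alpha_p\E\big[R^q\pi_j\,\partial_p\phi_{j,p}\big]=-q\sum_{p,j}\alpha_p\E\big[\phi_{j,p}\,\partial_p(R^q\pi_j)\big].
\]
Since $\partial_p\log(R^q\pi_j)\ll_qp^{-1/2}$ and $\sum\pi_j=1$, this is $O_q(d(\alpha)\E R^q)$. Integrate over $0\le s\le1$.
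\end{proof}

Let $F=V^\mu$ with $\mu$ real, and let $q$ be even. Expanding the $q$-th power, we deduce that
\begin{equation}\label{close}
\E\big(F(xe^{i\alpha})/F(x)-1\big)^q\ll d(\alpha)e^{Cd(\alpha)}.
\end{equation}
Here and in the next proof, constants may depend on $\mu$ and $q$.

\begin{theorem}[A uniform mollifier]\label{moll}
Given a real $\mu$, an even $q\ge2$ and $\eta>0$, there is $K$ with the following property. For each $X\ge2$ there is a linear operator $\mathcal J$, of norm $O_{\mu,q}(1)$ on $L^{2q}$, which maps functions of $(x_p)_{p\le X}$ to polynomials of height $\le X^K$ and satisfies
\[
\|V^{-\mu}\mathcal JV^\mu-1\|_q\le\eta\qquad\text{for all }V\in\mathcal E(X).
\]
\end{theorem}
\begin{proof}
Let $E_p$ denote integration over $x_p$. For a constant $a$ and a function $b$ of mean zero,
\[
\E|a+b|^{2q}-|a|^{2q}\asymp|a|^{2q-2}\E|b|^2+\E|b|^{2q}.
\]
Hence there is $r_0>0$ such that $E_p+w(1-E_p)$ is a contraction of $L^{2q}$ for all complex $|w|\le r_0$.

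Let $N$ be large, and put $N_p=\lceil N\sqrt{\log X/\log p}\,\rceil$ and $\lambda_p=N_p\log p$. For a small fixed $\gamma>0$ and $\re z>0$ define
\[
\mathcal T_z=\prod_{p\le X}\big(1-m_p(1-E_p)\big),\qquad m_p=(1-e^{-z\lambda_p})^\gamma .
\]
Write $m_p=\pi_p(1-w_p)$ with $\pi_p=\min(1,|m_p|)$. Then $w_p\ll\gamma$, so we may assume $|w_p|\le r_0$. Thus $\mathcal T_z$ is the average of the contractions
\[
\mathcal R_S=\prod_{p\in S}\big(E_p+w_p(1-E_p)\big),
\]
where the random set $S$ contains each $p$ independently with probability $\pi_p$.

Fix $S$ and put $d_S=\sum_{p\in S}1/p$. Let $F=V^\mu$, and let $F'$ be $F$ with the variables in $S$ replaced by independent copies. Then $\mathcal R_S$ treats $F'$ as a constant, and
\[
\frac{\mathcal R_SF-F}F=\frac{F'}F\cdot(\mathcal R_S-1)\Big(\frac F{F'}-1\Big).
\]
The replacement is a random rotation with $d(\alpha)\le\pi d_S$. By H\"older's inequality, Lemma \ref{stab} and \eqref{close}, the displayed function has $L^q$ norm $O(d_S^{1/2q}e^{Cd_S})$. The average of this bound over $S$ is $O(\bar d^{\,1/2q}e^{C\bar d})$, where $\bar d=\sum\pi_p/p$.

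With $y=2|z|N\log X$ we have $\pi_p\le\min\big(1,y^\gamma(\log p/\log X)^{\gamma/2}\big)$. Mertens' estimates give $\bar d\ll y^\gamma$ for $y\le1$ and $\bar d\ll\log2y$ for $y\ge1$. Therefore
\begin{equation}\label{Tz}
\|\mathcal T_zF/F-1\|_q\ll y^c+y^C .
\end{equation}
Take an integer $n>C+1$, put $\Lambda=K\log X$ with $K\ge N$, and define
\[
\mathcal T=\frac{n!}{2\pi i}\int_{(1)}\mathcal T_{s/\Lambda}\,e^ss^{-n-1}ds .
\]
The kernel has integral $1$. So $\mathcal T$ is bounded on $L^{2q}$, and \eqref{Tz} gives $\|\mathcal TF/F-1\|_q\ll(N/K)^c$. The operator $\mathcal T_z$ multiplies $x^r$ by $\prod(1-m_p)$, taken over the primes occurring in $r$, and $1-m_p\ll e^{-\lambda_p\re z}$. Moving the contour to the right shows that $\mathcal Tx^r=0$ whenever these $\lambda_p$ have sum greater than $\Lambda$.

Carry out this construction with $2q$ in place of $q$. Let $\mathcal J$ be $\mathcal T$ followed by convolution, in each $x_p$, with the Fej\'er kernel of order $N_p$. Every surviving monomial has height at most $e^\Lambda=X^K$. The convolution is an average of rotations by independent angles, and $|\alpha_p|$ has mean $O(N_p^{-1/2})$. So $d(\alpha)$ has mean $O(N^{-1/2})$ and $e^{Cd(\alpha)}$ has bounded mean. One more use of H\"older's inequality, Lemma \ref{stab} and \eqref{close} gives
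\[
\|\mathcal JF/F-1\|_q\ll(N/K)^c+N^{-c}.
\]
Choose $N$ and then $K$.
\end{proof}

\section{The Epstein zeta function at a near height}

Let $T$ be a near height, with $D\ge D_0$. Put $\beta=10^{-3}$. The absolute constants $\delta$ (small), $\eta$ (small), $D_0$ and $A$ (large), and $\varepsilon$ (small) are chosen in this order. We work on an interval $I=[t_0,t_0+T^{1-10\delta}]\subset[T,2T]$. The notation $D^{o(1)}$ refers to $D\to\infty$.

We start by decomposing $Z$. Let $\cO$ be the order of discriminant $-D$, with conductor $f$, class number $h$ and field of fractions $\mathbb K$ (see \cite{Cox}). By Siegel's theorem $h=D^{1/2+o(1)}$. Identify $\mathbb Z^2$ with an invertible ideal $\fa$, so that $Q_0(v)=\mathrm Nv/\mathrm N\fa$. With $\theta=\arg v$,
\[
Q(v)=\lambda Q_0(v)\big(\cosh\rho+\sinh\rho\cos2(\theta-\theta_0)\big),\qquad\rho\ll T^{\varepsilon-1}.
\]
Write $\exp(-it_0\rho\cos2(\theta-\theta_0))=\sum_{\nu\text{ even}}b_\nu e^{i\nu\theta}$. Here $b_0$ is real and $\sum|b_\nu|^2=1$. The terms with $|\nu|>T^{2\varepsilon}$ are negligible and are omitted.

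For each even $\nu$ there are $h$ characters $\chi$ of the invertible ideals with $\chi(v\cO)=e^{i\nu\arg v}$. Put
\[
\cL(s,\chi)=\sum_{\mathfrak b\subset\cO}\chi(\mathfrak b)\mathrm N\mathfrak b^{-s}=\sum_na_\chi(n)n^{-s}.
\]
The coefficients $a_\chi=a_{\bar\chi}$ are real and multiplicative. Let $j$ index the pairs $\{\chi,\bar\chi\}$ with $\chi^2\ne1$, and put
\[
c_j=\frac2{h\sqrt\lambda}\big(b_\nu\chi(\fa)+b_{-\nu}\bar\chi(\fa)\big),\qquad\xi_0=\log\frac{t_0}{\pi\lambda},\qquad\vartheta_0(t)=\vartheta(t)-t\log\lambda .
\]
Lemma \ref{afe} with $R=\delta L$, and orthogonality of characters, give for $t\in I$
\begin{equation}\label{dec}
Z(t)=b_0Z_{\rm gen}(t)+2\re\Big(e^{i\vartheta_0(t)}\sum_{j,n}\frac{c_ja_j(n)}{n^{\frac12+it}}\,\omega\Big(\frac{\log n-\xi_0}{\delta L}\Big)\Big)+E_0(t),\qquad\|E_0\|_I\ll T^{-\delta}.
\end{equation}
The first term comes from the real characters: $Z_{\rm gen}$ is the average of the Hardy functions of the forms $\lambda Q'$, with $Q'$ in the genus of $Q_0$. In deriving \eqref{dec} we replaced $t$ by $t_0$ in the slowly varying factors. These change by functions of size and variation $O(T^{2\varepsilon-10\delta})$, and $n\le T^{1+2\delta}$, so \eqref{gall} gives the bound for $E_0$.

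Put $\ell_{\chi,p}(x)=\sum_ia_\chi(p^i)p^{-i/2}x^i$. For $p\nmid f$ this is the usual Hecke factor. Let $e_\chi$ be the largest $e\mid f$ such that $\chi$ is trivial on the local units of the order of conductor $f/e$. Suppose $p^m\,\|\,f$ with $m\ge1$, and $p^n\,\|\,e_\chi$. An element of $\cO_p$ either lies in $p^m\cO_{\mathbb K,p}$, or is $p^i$ times a unit of the local order of conductor $p^{m-i}$, for some $i<m$. Summing over these elements gives
\[
\ell_{\chi,p}(x)=\sum_{i<n}x^{2i}+x^{2n}\ell^*(x).
\]
Here $\ell^*=1$ if $n<m$. If $n=m$, then $\ell^*$ is $1-\chi_{\mathbb K}(p)/p$ times the Hecke factor of the primitive character.

It follows that $\cL(s,\chi)$ is a Dirichlet polynomial times a primitive Hecke $L$-function. For $\chi^2\ne1$ it belongs to a cusp form of weight $|\nu|+1$ on $\Gamma_1(D)$. For each of the $D^{o(1)}$ real characters it is a product of two Dirichlet $L$-functions of conductor $\le D$ and a polynomial which is at most $D^{o(1)}$ on the critical line. Moreover $\sigma_j=\prod_{p\mid f}\ell_{j,p}(x_p)$ depends only on the primes dividing $e_j$, and
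\begin{equation}\label{sigma}
\E\log|\sigma_j|\ge0,\qquad|\sigma_j|+\sum_p|\partial_p\sigma_j|\log p\ll(\tau(e_j)\log2e_j)^C .
\end{equation}
Call $j$ \emph{regular} if $\tau(e_j)\log2e_j\le L^c$, where $c$ is so small that the second expression in \eqref{sigma} is then at most $L^{1/2000}$.

Up to Euler factors at the primes dividing $D$,
\begin{equation}\label{RS}
\sum_na_\chi(n)a_{\chi'}(n)n^{-s}=\cL(s,\chi\chi')\cL(s,\chi\bar\chi')/\zeta(2s).
\end{equation}
For the indices $j,j'$ this has a simple pole at $s=1$ if $j=j'$, and no pole there otherwise. Let $r_j$ be the residue.

\begin{lemma}\label{mass}
The sum of $|c_j|^2r_j$ over the regular $j$ is $\gg L^{-C}$. Over the other $j$ it is $O_m(L^{-m})$ for every $m$.
\end{lemma}
\begin{proof}
By \eqref{RS} and the class number formula, $r_j\ll h\lambda L^C\tau(e_j)^C$. If $\chi^4\ne1$, the classical inequality $\zeta_{\mathbb K}(s)^3|\cL(s,\chi^2)|^4|\cL(s,\chi^4)|\ge1$ for the primitive functions, with $s>1$, gives also $r_j\gg h\lambda L^{-C}$.

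For given $\nu$, at most $3h/\varphi(e)$ characters have $e\mid e_\chi$. Since $f$ has at most $L$ prime factors, $\sum_{e\mid f}(\tau(e)\log2e)^q/\varphi(e)\ll_qL_2^{C_q}$. Taking $q$ large proves the second assertion.

For the first, sum $|b_\nu\chi(\fa)+b_{-\nu}\bar\chi(\fa)|^2$ over all $\chi$. The result is $2h$ if $\fa^2$ is not principal. Otherwise, by Parseval's formula, it is $2h(1+J_0(y))$ for some real $y$, and this exceeds $h$. The irregular characters and the $D^{o(1)}$ characters with $\chi^4=1$ contribute less than $h/2$.
\end{proof}

For $X\ge D$ define, with $j$ running over the regular indices,
\[
a(n)=\sum_jc_ja_j(n),\qquad r_{j,X}=\frac{r_j}{\prod_{p\le X}\E|\ell_{j,p}|^2},\qquad\mathbf v_X=\Big(c_j\sqrt{r_{j,X}}\prod_{p\le X}\ell_{j,p}(x_p)\Big)_j,\qquad V_X=|\mathbf v_X|^2 .
\]
The next lemma says that $V_X$ acts as the variance of our series, given the primes up to $X$.

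\begin{lemma}[Mean values]\label{mv}
There is an absolute constant $C_0$ such that the following hold when $\delta$ is small.

\emph{(i)} Let $T^\varepsilon\le Y\le T^{1/C_0}$. Let $M(\xi,x)=\sum M_r(\xi)x^r$ be a polynomial of height $\le Y$ in the $x_p$ with $p\le X$. Suppose that the $M_r$ are supported in $[C_0\log Y,(1+4\delta)L]$ and that $M_r^{(i)}\ll_iY^{i+1}$. Then
\[
\Big\|\sum_{r,n}M_r(\log nr)\frac{a(n)}{\sqrt n}(nr)^{-it}\Big\|_I^2\ll\int\E\big(|M(\xi,x)|^2V_X\big)d\xi+O(1/Y).
\]
The same holds for any other set of indices $j$.

\emph{(ii)} Let $X\le T^\delta$, and let $\mathbf z=(z_j)$ be smooth and supported in $[\beta L,10\beta L]$. Summing over the $m$ free of primes $\le X$, we have
\[
\sum_m\frac1m\Big|\sum_j\frac{a_j(m)z_j(\log m)}{\sqrt{r_{j,X}}}\Big|^2\asymp\int|\mathbf z|^2,
\]
up to an additive error $O\big(T^{-c}\sum_{i\le C}\int|\mathbf z^{(i)}|^2\big)$.
\end{lemma}
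\begin{proof}
Let $h_1,h_2$ be coprime and composed of primes $\le X$. Let $g$ be supported in $[\xi_1,\xi_1+1]$, with its first $C$ derivatives bounded. We claim that
\begin{multline}\label{shift}
\sum_{h_1n-h_2n'=l}\frac{a_j(n)a_{j'}(n')}{\sqrt{nn'}}\,g(\log h_1n)\\
=1_{l=0,\ j=j'}\;r_{j,X}\,\E\Big[x^{h_1/h_2}\prod_{p\le X}|\ell_{j,p}|^2\Big]\int g+O\big((h_1h_2(1+|l|)T^\varepsilon)^Ce^{-c\xi_1}\big).
\end{multline}
For $l=0$ the generating series is \eqref{RS}, altered at the primes dividing $Dh_1h_2$. Move the contour to $\re s=\frac34$ and use the convexity bound.

For $l\ne0$ we follow the method of \cite{BlH,Ve}. We may assume $|l|\le e^{\xi_1}/2$. Put $m=|\nu|+1$, and lift the cusp form to a function $F_j$ on $\Gamma_1(D)\backslash\mathrm{SL}_2(\mathbb R)$. In Iwasawa coordinates,
\[
F_j(\mathsf n(u)\mathsf a(y))=\sum_n\frac{a_j(n)}{\sqrt n}\mathcal W(ny)e^{2\pi inu},\qquad\mathcal W(y)=(4\pi y/m)^{m/2}e^{m/2-2\pi y}.
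\]
The Rankin--Selberg formula expresses the norm of $F_j$ through $r_j$. Hence $F_j$ and its derivatives of bounded order are $O(T^{C\varepsilon})$.

At the cost of a power of $m$ in these bounds, $\mathcal W$ can be replaced by any smooth $\phi$ supported in $[\frac14,4]$. To do so, cut $\phi$ into pieces of length $c/m$, and move each by a right translation to the region where $\mathcal W\asymp1$. Then convolve on the right, along $\mathsf n(u)$, with the Fourier transform of its quotient by $\mathcal W$.

Our sum thus becomes the $l$-th Fourier coefficient of $F_j(\mathsf a(h_1)\,\cdot)\overline{F_{j'}(\mathsf a(h_2)\,\cdot)}$ on the closed horocycle of height $y=e^{-\xi_1}$. This function is invariant under $\Gamma_1(q)$, where $q=Dh_1h_2$. For a function on $\Gamma_1(q)\backslash\mathrm{SL}_2(\mathbb R)$ with bounded derivatives, such a coefficient is $O((q|l|)^Cy^c)$. This is the equidistribution of horocycles, obtained by thickening from Selberg's bound $\lambda_1\ge\frac3{16}$ (see \cite[\S9]{Ve}). So \eqref{shift} holds.

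For (i), majorize $1_I$ by a function whose Fourier transform is supported within $1/|I|$ of the origin, and expand the square. Write $r/r'=h_1/h_2$ and apply \eqref{shift}. The main terms add up to the stated integral. Terms with $l\ne0$ occur only when $e^{\xi_1}\gg|I|$ and $l\ll Y^3T^{14\delta}$, and each differentiation of their weights costs $O(YT^{10\delta})$. So the total error is $\ll Y^C(Y^{-cC_0}+T^{C\delta-c})\ll1/Y$.

For (ii), the contour argument gives, for squarefree $d$,
\[
\sum_{d\mid m}\frac{a_j(m)a_{j'}(m)}m\,g(\log m)=1_{j=j'}\,r_j\prod_{p\mid d}\Big(1-\frac1{\E|\ell_{j,p}|^2}\Big)\int g+O\big((dT^\varepsilon)^Ce^{-c\xi_1}\big).
\]
The summands in (ii) are non-negative. Remove the primes dividing $f$ by M\"obius inversion. Remove the other primes $\le X$ by upper and lower sieve weights of dimension $4$ and level $T^{c\beta}$. These weights do not depend on $j$. For small $\delta$, the fundamental lemma \cite[Lemma 6.3]{IK} puts the main term for each $j$ within a factor $2$ of $\int|z_j|^2$. The errors are acceptable, since $1/r_{j,X}\ll T^{C\varepsilon}$.
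\end{proof}

The factors $\sigma_j$ may vanish, so we regularize $V_X$. Let $\bar V_X$ be $V_X$ with every $\sigma_j$ replaced by $1$. For a number $\kappa>0$, to be chosen in Lemma \ref{kappa}, put
\[
V_X^*=V_X+L^{-1/100}\bar V_X+\kappa .
\]

\begin{lemma}\label{reg}
Let $T^\varepsilon\le X_1\le X\le T$.

\emph{(i)} For real $q$ and $v$,
\[
\E\Big(\frac{V_X^*(xp^{iv})}{V_X^*(x)}\Big)^q\ll_q(1+|v|L)^{C_q},\qquad\E\Big(\frac{V_{X_1}^*}{V_X^*}\Big)^q\ll_q\Big(\frac{\log X}{\log X_1}\Big)^{C_q}.
\]

\emph{(ii)} Given $\mu,q$ and $\eta'>0$, there is a polynomial $U$ in the $x_p$ with $p\le X$, of height $\le X^{K(\mu,q,\eta')}$, such that $\|(V_X^*)^{-\mu}U-1\|_q\le\eta'$.

\emph{(iii)} The Fourier coefficients of $\mathbf u^0=\mathbf v_X/\sqrt{V_X^*}$ satisfy $\sum_r|\mathbf u^0_r|^2\log\operatorname{ht}(r)\ll\log X$.
\end{lemma}
\begin{proof}
When the $x_p$ with $p\mid f$ are fixed, $V_X^*$ belongs to $\mathcal E(X)$. Also $V_X^*=(\bar V_X+\kappa)y$, where the first factor does not involve these variables and $L^{-1/100}\le y\le2L^{1/1000}$.

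(i) Rotating the variables with $p\mid f$ changes $V_X^*$ by a factor at most $\min(e^{|v|L^{1/50}},L^{1/50})\ll1+|v|L$. For the other variables apply Lemma \ref{stab}, with $d(\alpha)\ll\log(2+|v|L)$. Next, $V_{X_1}^*$ is the average of $V_X^*$ over the $x_p$ with $p>X_1$. The second bound therefore follows from Jensen's inequality and Lemma \ref{stab}.

(ii) Truncate each factor of $\sigma_j$ at degree $L^{1/10}$. Replace $y^\mu$ by its Taylor polynomial of degree $L^{1/10}$ about $2L^{1/1000}$. This turns $F=(V_X^*)^\mu$ into $\tilde F=F(1+O(e^{-L^{1/20}}))$, which is a polynomial of height $\le e^{L^{1/4}}$ in the variables with $p\mid f$. Put $U=\mathcal J\tilde F$, with $\mathcal J$ acting on the other variables. In those variables $\|F\|_{2q}\|1/F\|_{2q}\ll L^C$ by Lemma \ref{stab}. So $\mathcal J(\tilde F-F)/F$ is negligible, and Theorem \ref{moll} applies.

(iii) The sum is at most $\sum_p\|\partial_p\mathbf u^0\|_2^2\log p$. For $p\nmid f$ we have $|\partial_p\mathbf u^0|\ll p^{-1/2}$. The primes dividing $f$ contribute $O(L^{1/50})$.
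\end{proof}

We turn to $Z_{\rm gen}$. Suppose that $D\le L^C$, $\nu=0$ and $X\ge e^{\sqrt L}$. By the Siegel--Walfisz theorem for ring class characters,
\begin{equation}\label{SW}
r_{j,X}\asymp\frac1{\log X},\qquad\sum_{e^{\sqrt L}<p\le X}\frac{a_j(p)a_{j'}(p)}p=1_{j=j'}\log\frac{\log X}{\sqrt L}+O(1).
\end{equation}
The following lemma is modelled on \cite{RS}.

\begin{lemma}\label{upper}
Let $\cL(s)=\sum b(n)n^{-s}$ be a primitive Dirichlet $L$-function of conductor $\le T^\varepsilon$, or a fixed function $\cL(s,\chi)$ with $\nu=0$ and $\chi^2\ne1$. Put
\[
\cP=\sum_{p\le T^{1/L_2^2}}\frac{b(p)x_p}{\sqrt p},\qquad M=\sum_{i\le1000L_2}\frac{(-\cP)^i}{i!}.
\]
Then $|M|\asymp e^{-\re\cP}$ wherever $|\cP|\le L_2$, and $\|M(t)\cL(\frac12+it+iu/L)\|_I\ll_AL_2^C$ for $|u|\le2A$.
\end{lemma}
\begin{proof}
The first assertion is clear. From $\E|\cP|^{2i}\le i!(5L_2)^i$ we get $\|M-e^{-\cP}\|_4\ll L^{-100}$.

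In degree one, the approximate functional equation reduces us to a sum $\sum b(n)n^{-\frac12-it-iu/L}g(\log n/L)$, where $g$ is smooth and vanishes beyond $0.6$. By \eqref{gall} it suffices to estimate its product with $M$ on the torus. There the sum is an average, against a rapidly decreasing function of $v$, of the Euler products over $p\le T$ at $\frac12+(1+iv+iu)/L$. Each product has $L^4$ norm $O(L^{20})$. After multiplication by $e^{-\cP}$ it has $L^2$ norm $O((L_2+|u|+|v|)^C)$, by independence and Mertens' estimates.

In degree two use Lemma \ref{afe}, and treat a smooth initial part with $n\le T^{0.6}$ in the same way. To the rest apply Lemma \ref{mv}(i), whose proof does not need $D\ge D_0$, with $X=T^{1/L_2^2}$. The same estimate for Euler products, together with \eqref{SW}, gives the result.
\end{proof}

\begin{lemma}\label{kappa}
Let $X$ be a fixed power of $T$ with $T^\varepsilon\le X\le T$. If $D_0$ is large in terms of $\eta$, there is $\kappa\ge L^{-C}$ such that $V_X^*\le3V_X$ with probability at least $\frac34$, and
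\[
\int_{-2A}^{2A}|b_0Z_{\rm gen}(t+u/L)|\,du=o(\sqrt{\kappa L})\qquad\text{outside a proportion }\eta .
\]
\end{lemma}
\begin{proof}
Let $S=\max(2,\sup|\sigma_j|^2)$, taken over the regular $j$. Then $S\le\min(L^{1/1000},D^{o(1)})$. The function $\log(V_X/\bar V_X)$ is at most $\log S$. Its mean is non-negative, by concavity and \eqref{sigma}. Hence $V_X\ge S^{-10}\bar V_X$ with probability at least $\frac{10}{11}$. For the first assertion it is therefore enough that $\bar V_X\ge S^{10}\kappa$ with probability $0.9$.

By Lemma \ref{mass} and Jensen's inequality, $\E(1/\bar V_X)\ll L^C$. So $\bar V_X\ge L^{1-C_1}$ with probability $0.99$, for an absolute $C_1$. Let $C_2$ be large in terms of $C_1$.

If $D>L^{C_2}$, take $\kappa=L^{-C_1}$. The second moment of Dirichlet $L$-functions shows that $|Z_{\rm gen}|$ has mean $O(D^{-1/5}L)$ on $I$, which suffices.

Now let $D\le L^{C_2}$, and put $\mu_0=b_0^2/(h^2\lambda)$. There are $\gg h$ regular indices with $\nu=0$ and $|\re\chi(\fa)|\ge\frac12$. Restricting to these, \eqref{SW} gives
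\[
\bar V_X\gg\frac{\mu_0}Le^\Phi,\qquad\Phi=\log\sum_j\exp\Big(\sum_{p\le X,\ p\nmid f}\log|\ell_{j,p}|^2\Big).
\]
Each $\log|\ell_{j,p}|^2$ has mean zero and equals $2a_j(p)p^{-1/2}\re x_p+O(1/p)$. Following \cite{Ch}, replace it by $a_j(p)\sqrt{2/p}\,\gamma_p$, one prime at a time, where the $\gamma_p$ are independent standard Gaussians. The derivatives of $\log\sum e^{y_j}$ of order at most three have bounded $\ell^1$ norm. So $\E\Phi$ changes by $O(\sum p^{-3/2})$.

By \eqref{SW} the resulting Gaussian sums are $\gg\sqrt{L_2}$ apart in $L^2$. Sudakov's inequality \cite[Theorem 3.18]{LT} then gives $\E\Phi\gg\sqrt{L_2\log h}$. Changing $x_p$ changes $\Phi$ by $O(p^{-1/2})$, so its variance is $O(L_2)$. Since $\log D\ll L_2$, the first assertion holds with
\[
\kappa=L^{-C_1}+\mu_0e^\Lambda/L,\qquad\Lambda=c\sqrt{L_2\log D}.
\]
Finally, apply Lemma \ref{upper} to the $D^{o(1)}$ Dirichlet $L$-functions in $Z_{\rm gen}$. By moments and \eqref{transfer}, $|\cP(t)|\le\Lambda/20$ outside a proportion $O(D^{-c})$. So each of them satisfies $\int_{-2A}^{2A}|\cL|^2du\le e^{\Lambda/4}$ outside a proportion $O(D^{-c})+O_A(L_2^Ce^{-\Lambda/10})$. These proportions add up to less than $\eta$. For the remaining $t$, the integral in the statement is at most $\sqrt{\mu_0}D^{o(1)}e^{\Lambda/4}=o(\sqrt{\kappa L})$.
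\end{proof}

\begin{theorem}\label{near}
There are absolute constants $\varepsilon>0$ and $D_0$ such that $N_0(T,Q)\gg T\log T$ at every large near height with $D\ge D_0$.
\end{theorem}
\begin{proof}
Apply Lemma \ref{reg}(ii) with $\mu=-\frac14$, and take the squared modulus. For an absolute $K$ and $X=T^{\delta/K}$, we obtain a polynomial $W\ge0$ of height $\le T^\delta$ with
\[
\big\|W\sqrt{V_X^*}-1\big\|_8\le\tfrac1{10},
\]
where $\kappa$ is given by Lemma \ref{kappa}. Fix a smooth $g$ with $1_{[5\beta,6\beta]}\le g\le1_{[4\beta,7\beta]}$, and put
\[
P(x)=\sum_{r,n}W_r\frac{a(n)}{\sqrt n}\,g\Big(\frac{\log nr}L\Big)x^{nr}.
\]
This is one band of frequencies of $WZ$. We show that it is often large, and then that it must usually be small if $Z$ has few sign changes.

\medskip\noindent\emph{Step 1: $P$ is often large.} Put $\mathbf u=W\mathbf v_X$. Then $\|\mathbf u\|_4\le2$, $\|\mathbf u-\mathbf u^0\|_2\le\frac1{10}$ and $\|\mathbf u^0\|_2\ge\frac12$. For small $\delta$, Lemma \ref{reg}(iii) shows that $\sum_{|\log r|\le\beta L/4}|\mathbf u_r|^2\gg1$. Define
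\[
\mathbf z(\xi)=\sum_r\mathbf u_rx^rg\Big(\frac{\xi+\log r}L\Big).
\]
Thus $\E|\mathbf z(\xi)|^2\gg1$ for $5.25\beta L\le\xi\le5.75\beta L$. On the other hand $\mathbf z(\xi)$ is an integral of rotations of $\mathbf u$ against a measure of bounded mass. So it has bounded $L^4$ norm, and so do its derivatives.

With $m$ running over the integers free of primes $\le X$,
\[
P=\sum_m\frac{A_mx^m}{\sqrt m},\qquad A_m=\sum_j\frac{a_j(m)z_j(\log m)}{\sqrt{r_{j,X}}}.
\]
Let $\Theta$ be the same sum with the extra factor $g(\log m/L)^2$, and put $\Sigma=\sum_mg(\log m/L)^2|A_m|^2/m$. Integrate first over the $x_p$ with $p>X$. Each $m$ has $O(1)$ prime factors, so Lemma \ref{mv}(ii) gives
\[
\E P\overline\Theta=\E\Sigma\gg L,\qquad\E|\Theta|^4\ll\E\Sigma^2\ll L^2 .
\]
Also $\|P\|_I^2\ll L$ by Lemma \ref{mv}(i). By \eqref{transfer} and H\"older's inequality, there is $c_0>0$, independent of $\eta$ and $A$, such that
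\begin{equation}\label{large}
|P(t)|\ge c_0\sqrt L\qquad\text{on a proportion $c_0$ of }I .
\end{equation}

\medskip\noindent\emph{Step 2: splitting the series.} Suppose from now on that $Z$ has at most $\eta|I|L/A$ sign changes in $I$. We say \emph{usually} for ``outside a proportion $O(\eta)$'', with an absolute constant.

Split the weight in \eqref{dec} as $g_0+g_1+g_2$, where $g_0(\xi)=k(A^2\xi/L)$ and $(g_0+g_1)(\xi)=k(\xi/(\beta L))$ for $\xi=\log n\ge0$. Then
\[
Z=2\re\big(e^{i\vartheta_0}(H+F_1+F_2)\big)+E,\qquad F_i(t)=\sum_na(n)g_i(\log n)n^{-\frac12-it}.
\]
Here $H$ collects all terms with weight $g_0$. The term $E$ consists of $b_0Z_{\rm gen}$, $E_0$ and the remaining irregular terms. By Lemmas \ref{mass}, \ref{mv}(i) and \ref{kappa}, usually $\int_{-2A}^{2A}|E(t+u/L)|\,du=o(\sqrt{\kappa L})$.

Both $W(t)$ and $W'(t)/L$ have mean square $O(1/\kappa)$. Hence usually $W(t+u/L)\le A\kappa^{-1/2}$ for all $|u|\le2A$, and $E$ contributes $o(\sqrt L)$ to the integrals of $WZ$ below. Usually Lemma \ref{flat} applies to $H$. In its first alternative we absorb $H$ into $E$, so we may assume the second.

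Lemma \ref{mv} does not apply to $WF_1$, because $W$ is too long. We therefore introduce a second scale. By Lemma \ref{reg}(ii) there is $K_1=K_1(\eta)$ with the following property. For $X_1=T^{1/(2C_0K_1A^2)}$, there are polynomials $W_1,U_1$ of height $\le X_1^{K_1}$ which approximate $(V_{X_1}^*)^{-1/2}$ and $(V_{X_1}^*)^{1/2}$ respectively, with relative error at most $\eta$ in $L^8$. By \eqref{transfer}, usually
\begin{equation}\label{one}
|W_1(t)U_1(t)|\ge\tfrac12,\qquad|W_1(t)|\le A\kappa^{-1/2}.
\end{equation}
For $|u|\le T^\varepsilon$ and $i=1,2$ we have, with an absolute exponent $C$,
\begin{equation}\label{crude}
\|W_1(t)F_i(t+u/L)\|_I\ll_\eta(A+|u|)^C\sqrt L,\qquad\|U_1(t)W(t+u/L)\|_I\ll_\eta(A+|u|)^C .
\end{equation}
For the first bound apply Lemma \ref{mv}(i) at the scale $X_1$. By Fourier inversion of $g_i$, the polynomial $M(\xi,x)$ is an integral of the rotations $W_1(xp^{iv+iu/L})$, with a density of modulus $|\hat g_i(v)|/2\pi$. Lemma \ref{reg}(i) bounds the weighted norm of each rotation. The second bound follows from \eqref{transfer}, H\"older's inequality and both parts of Lemma \ref{reg}(i).

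Put $y_0=\xi_0/L$, which is close to $1$. For $|u|\le2A$ we have $\vartheta_0(t+u/L)=\vartheta_0(t)+y_0u+O(T^{-9\delta})$. By Lemma \ref{flat}, the positive and negative parts of $\re(e^{i\vartheta_0}H)$ both have integral $\gg|H(t)|$ over $0\le u\le7$. Usually $Z$ has no sign change there, and then $H(t)\ll\int_0^7(|F_1|+|F_2|+|E|)\,du$. So, for large $A$, usually
\begin{equation}\label{H}
|W_1(t)H(t)|\le A^C\sqrt L .
\end{equation}
The bounds \eqref{one}--\eqref{H} also make the error in the linearization of $\vartheta_0$ negligible.

\medskip\noindent\emph{Step 3: removing $H$ and $F_1$.} Define the Schwartz function $\Psi$ by $\hat\Psi(y_0-y)=g(y)$, and put
\[
\phi_1(u)=k(u/A),\qquad\phi_2(u)=\Psi(u)k(u/A^{1/4}).
\]
On $|y\pm y_0|\le3\beta$, both Fourier transforms and all their derivatives are $O_m(A^{-m})$ for every $m$. By Cauchy's estimates and Lemma \ref{flat}, this remains true after multiplying $\phi_i$ by $H(t+u/L)/H(t)$ or its conjugate.

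As functions of $u$, both $W(t+u/L)$ and $(WF_1)(t+u/L)$ have their frequencies in $[-\frac52\beta,\frac52\beta]$. In integrals against them we may therefore cut off the Fourier transforms smoothly to $|y\pm y_0|\le3\beta$. It follows that the contribution of $H+F_1$ to $\int\phi_i(u)(WZ)(t+u/L)\,du$ is
\[
\ll_m\int(A+|u|)^{-m}\,W(t+u/L)\big(|H(t)|+|F_1(t+u/L)|\big)du .
\]
The range $|u|>T^\varepsilon$ is negligible by trivial bounds and the rapid decay of the kernel. In the other range multiply by $|W_1(t)U_1(t)|$ and use \eqref{one}--\eqref{H}, with $m$ a large absolute constant. For large $A$ the contribution is usually at most $\sqrt L/A$.

\medskip\noindent\emph{Step 4: the contradiction.} For a Schwartz function $\psi$, apply Lemma \ref{mv}(i) at the scale $X$ with
\[
M_r(\xi)=W_r\,g_2(\xi-\log r)\,\hat\psi(y_0-\xi/L).
\]
Since $g_2$ varies on the scale $\delta L$, Fourier inversion and Lemma \ref{reg}(i) give $\E(|M|^2V_X)\ll|\hat\psi(y_0-\xi/L)|^2$. Thus
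\begin{equation}\label{white}
\Big\|\int\psi(u)e^{iy_0u}(WF_2)(t+u/L)\,du\Big\|_I^2\ll L\int|\psi|^2+o(1),
\end{equation}
with a constant independent of $\eta$ and $A$.

Take $\psi=\phi_1$. With Step 3, this shows that usually $|\int\phi_1(u)(WZ)(t+u/L)\,du|\le\eta^{-1}\sqrt{AL}$. Since $W\ge0$, Lemma \ref{sign} applies to $WZ$, with $B=2A^{1/4}$. It shows that usually
\[
\int\phi_2(u)(WZ)(t+u/L)\,du\ll\eta^{-2}A^{-1/4}\sqrt L .
\]
By Step 3 only $F_2$ matters in this integral. By \eqref{white} we may then replace $\phi_2$ by $\Psi$, usually with an error $O(\sqrt L/A)$. After this replacement the term containing $F_2$ equals $e^{i\vartheta_0(t)}P(t)$, and the term containing $\overline{F_2}$ vanishes. So usually $P(t)\ll\eta^{-2}A^{-1/4}\sqrt L$.

This contradicts \eqref{large} when $\eta$ is small and $A$ is then large. Finally choose $\varepsilon$ so small that $T^\varepsilon\le X_1$ and the earlier restrictions on it hold. Each interval $I$ then contains more than $\eta|I|L/A$ sign changes, and we sum over disjoint intervals.
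\end{proof}

\section{The zeros of the Epstein zeta function}

Only finitely many classes of integral forms remain. Those of fundamental discriminant are covered by \cite{Re}. We treat them all by Selberg's idea of a dominant term, using two facts from \cite[\S3]{Re} about the Dedekind zeta function of a fixed imaginary quadratic field $\mathbb K$ and its Hardy function $Z_{\mathbb K}$. Here $I=[T,2T]$.
\begin{enumerate}
\item There is a non-negative weight whose product $G$ with $Z_{\mathbb K}$ satisfies $\|G\|_I\ll1$ and, for each fixed $A\ge1$, $\|\int_0^AG(t+u/L)\,du\|_I^2\ll A^{5/3}$. Moreover $\int_0^A|G(t+u/L)|\,du\gg A$ outside a proportion $O(A^{-1/3})$.
\item For some $z$ with $\log z\asymp L$, the function $\log|\zeta_{\mathbb K}(\frac12+it)|-\re\sum_{p<z}(1+\chi_{\mathbb K}(p))p^{-\frac12-it}$ has bounded mean square.
\end{enumerate}

\begin{lemma}\label{fixed}
If $Q$ is proportional to an integral form, then $N_0(T,Q)\gg_QT\log T$.
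\end{lemma}
\begin{proof}
In the notation of section 4, $Z$ is a constant multiple of $e^{i\vartheta_0}\sum_\chi\chi(\fa)\cL(\frac12+it,\chi)$, summed over the characters with $\nu=0$. The function $\cL(s,1)$ is $\zeta_{\mathbb K}(s)$ times a fixed non-zero Dirichlet polynomial. Put $\cP_\chi(t)=\sum_{p\le T^{1/L_2^2}}a_\chi(p)p^{-\frac12-it}$. By Lemma \ref{upper} and fact 2, outside a proportion $o(1)$,
\[
\log|\cL(\tfrac12+it,\chi)|\le\re\cP_\chi(t)+L_2^{1/4},\qquad\log|\cL(\tfrac12+it,1)|\ge\re\cP_1(t)-L_2^{1/4}.
\]
By the method of moments, the functions $\re\cP_\chi/\sqrt{L_2}$, with $\chi$ taken up to conjugation, tend to independent centred Gaussians. So $\re\cP_1$ exceeds all the others by $L_2^{1/3}$ on a proportion at least $2^{-h-1}$.

On intervals of length $A/L$, the $\cP_\chi$ and the fixed polynomial vary by negligible amounts in mean square. Hence for almost all such $t$ there is $c(t)\ne0$ with
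\[
Z(t+u/L)=c(t)(1+o(1))Z_{\mathbb K}(t+u/L)
\]
for all $u\in[0,A]$ outside a set of measure $o(1)$. Take $A$ large in terms of $Q$. By fact 1 and the Cauchy--Schwarz inequality, outside a proportion $2^{-h-2}$ the function $Z_{\mathbb K}(t+u/L)$ takes each sign on a subset of $[0,A]$ of measure $\gg_Q1$. So $Z$ changes sign in $[t,t+A/L]$ for a positive proportion of $t$.
\end{proof}

We can now prove \eqref{goal}.

\begin{theorem}[Main Theorem]\label{main}
There is an absolute constant $c>0$ with the following property. For every real positive definite binary quadratic form $Q$ and every $T\ge T_0(Q)$, the function $Z_2(s,Q)$ has at least $cT\log T$ zeros $\frac12+it$ of odd order with $T\le t\le2T$.
\end{theorem}
\begin{proof}
Fix $\varepsilon$ and $D_0$ as in Theorem \ref{near}. Suppose that $Q$ is not proportional to an integral form with $D<D_0$. The normalized forms with $D<D_0$ make up a closed discrete set, so $D\ge D_0$ at every large near height. Theorems \ref{far} and \ref{near} then cover all large $T$, with absolute constants. The other forms give only finitely many zeta functions, and Lemma \ref{fixed} applies to each of them.
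\end{proof}

\begin{remark}
We have not computed $c$, and the use of Siegel's theorem makes $D_0$ ineffective as written. The theorem determines the order of $N_0(T,Q)$, but not the exact proportion of critical zeros.
\end{remark}

\section{Examples}

\begin{example}[The diagonal Epstein zeta function]
For every real $\xi>0$, the continuation of $\sum(m^2+\xi n^2)^{-s}$ has $\asymp T\log T$ critical zeros up to height $T$. This includes $\xi=\sqrt2$, $\xi=\pi$ and every positive Liouville number. It holds although, for large $\xi$, the Selberg--Chowla formula exhibits a real zero in $(\frac12,1)$; see \cite[Corollary 4.1]{RY}.
\end{example}

\begin{example}[Eisenstein series]
For $z=x+iy$ and $Q(m,n)=|mz+n|^2/y$ we have $Z_2(s,Q)=2\zeta(2s)E(z,s)$, where $E$ is the Eisenstein series of the modular group. Since $\zeta(1+2it)\ne0$, every point $z$ of the upper half-plane lies on the nodal set of $E(\cdot,\frac12+it)$ for at least $cT\log T$ values of $t\in[T,2T]$, once $T$ is large.
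\end{example}

\begin{example}[Zeta functions of ideal classes]
The zeta function of any class of invertible ideals, in any imaginary quadratic order, has at least a fixed absolute proportion of its zeros on the critical line. Thus the theorem of \cite{Re} holds with no restriction on the discriminant and no loss in the class number.
\end{example}

\begin{thebibliography}{99}
\bibitem{BSS} S. Baier, K. Srinivas and U. K. Sangale, A note on the gaps between zeros of Epstein's zeta-functions on the critical line, \emph{Funct. Approx. Comment. Math.} 57 (2017), 235--253.
\bibitem{BaH} J. Bajpai and K. Holm, Spectral $L^2$-bounds on Eisenstein series and Diophantine properties of quadratic forms, arXiv:2610.37420.
\bibitem{BlH} V. Blomer and G. Harcos, The spectral decomposition of shifted convolution sums, \emph{Duke Math. J.} 144 (2008), 321--339.
\bibitem{BoH} E. Bombieri and D. A. Hejhal, On the distribution of zeros of linear combinations of Euler products, \emph{Duke Math. J.} 80 (1995), 821--862.
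\bibitem{Ca} J. W. S. Cassels, Footnote to a note of Davenport and Heilbronn, \emph{J. London Math. Soc.} 36 (1961), 177--184.
\bibitem{Ch} S. Chatterjee, A simple invariance theorem, arXiv:math/0508213.
\bibitem{Cox} D. A. Cox, \emph{Primes of the Form $x^2+ny^2$}, Wiley, 1989.
\bibitem{DH} H. Davenport and H. Heilbronn, On the zeros of certain Dirichlet series, \emph{J. London Math. Soc.} 11 (1936), 181--185, 307--312.
\bibitem{EI} A. Eskenazis and P. Ivanisvili, Polynomial inequalities on the Hamming cube, arXiv:1902.02406.
\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori, \emph{Ann. of Math.} 161 (2005), 679--725.
\bibitem{HL} G. H. Hardy and J. E. Littlewood, The zeros of Riemann's zeta-function on the critical line, \emph{Math. Z.} 10 (1921), 283--317.
\bibitem{Hu} M. N. Huxley, \emph{Area, Lattice Points, and Exponential Sums}, Oxford, 1996.
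\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Ko} H. Kober, Nullstellen Epsteinscher Zetafunktionen, \emph{Proc. London Math. Soc.} 42 (1936), 1--8.
\bibitem{La} Y. Lamzouri, Isolated zeros of the Riemann zeta function and zeros of linear combinations of Dirichlet $L$-functions, arXiv:2610.26841.
\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.
\bibitem{MN} M. Mendel and A. Naor, Nonlinear spectral calculus and super-expanders, \emph{Publ. Math. IH\'ES} 119 (2014), 1--95.
\bibitem{PT} H. S. A. Potter and E. C. Titchmarsh, The zeros of Epstein's zeta-functions, \emph{Proc. London Math. Soc.} 39 (1935), 372--384.
\bibitem{RS} M. Radziwi\l\l\ and K. Soundararajan, Selberg's central limit theorem for $\log|\zeta(\frac12+it)|$, \emph{Enseign. Math.} 63 (2017), 1--19.
\bibitem{Re} I. S. Rezvyakova, The Epstein zeta-function contains a positive proportion of non-trivial zeros on the critical line, arXiv:2411.18492.
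\bibitem{RY} P. Ribeiro and S. Yakubovich, On the Epstein zeta function and the zeros of a class of Dirichlet series, arXiv:2112.10561.
\bibitem{Se} A. Selberg, On the zeros of Riemann's zeta-function, \emph{Skr. Norske Vid. Akad. Oslo I} (1942), no. 10.
\bibitem{Ti} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford, 1986.
\bibitem{Ve} A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, \emph{Ann. of Math.} 172 (2010), 989--1094.
\end{thebibliography}
\end{document}
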